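\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\La{\Lambda}
\def\om{\omega}
\def\sS{{\mathcal S}}
\def\sT{{\mathcal T}}
\def\sC{{\mathcal C}}
\def\sA{{\mathcal A}}
\def\sG{{\mathcal G}}
\def\Tc{T_{\mathrm c}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}
\title{A continuous phase transition in the\\
three-dimensional lattice superconductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Halperin, Lubensky and Ma argued in 1974 that fluctuations of the magnetic
field make the superconducting transition discontinuous. Dasgupta and
Halperin predicted in 1981 that the transition of the three-dimensional
lattice superconductor is nevertheless continuous. We prove their prediction
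when the bare penetration depth is sufficiently small. There is no latent
heat, the monopole order parameter is continuous and vanishes at the critical
temperature, and the monopole correlation length diverges there. The proof
uses correlation inequalities that tolerate weak interactions of either sign,
and an infrared bound that requires no Gaussian domination.

\medskip\noindent
{\bf Keywords} Lattice superconductor, Abelian Higgs model, Villain model,
inverted XY transition, continuous phase transition.

\medskip\noindent
{\bf Mathematics Subject Classification (2020)} 82B20, 82B26, 81T25, 60K35.
\end{abstract}

\section{Introduction}\label{sec:intro}
A superconductor is described, in the London approximation, by the phase of
its condensate and by the magnetic vector potential. On the cubic lattice
these become angles $\varphi_x$ on the vertices and real numbers $A_e$ on the
edges. The \emph{lattice superconductor} has Hamiltonian
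\be\label{ham}
H=\frac1{2\lambda^2}\sum_e\bigl((\nabla\varphi)_e-A_e-2\pi m_e\bigr)^2
+\frac12\sum_p(\operatorname{curl}A)_p^2,
\ee
where the second sum is over plaquettes, and the $m_e$ are integers to be
summed over. A configuration has weight $e^{-H/T}$ at temperature $T$. The
parameter $\lambda>0$ is the bare penetration depth, in units of the lattice
spacing. In gauge theory this is the non-compact Abelian Higgs model with
fixed-length Higgs field and Villain action. The squared charge is $T$, and
the hopping parameter is $1/(\lambda^2T)$.

When $A$ is set to zero one obtains the Villain form of the XY model, whose
transition is expected to be continuous. Halperin, Lubensky and Ma
\cite{HLM} argued that a fluctuating $A$ always makes the transition of first
order, much as in the four-dimensional mechanism of Coleman and Weinberg
\cite{CW}. Dasgupta and Halperin \cite{DH} disputed this conclusion. Using a
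duality due to Peskin \cite{Pes} and to Thomas and Stone \cite{TS}, together
with simulations, they predicted that \eqref{ham} has a continuous
transition, resembling that of the XY model with the temperature axis
reversed. Their `inverted XY' picture has good numerical support, see for
example \cite{OT}.

Our purpose is to prove that the transition of \eqref{ham} is continuous for
all sufficiently small $\lambda$. The precise statement is Theorem
\ref{main}. It shows that gauge fluctuations need not produce a first-order
transition in three dimensions. Larger values of $\lambda$ are not covered,
and we do not identify the critical exponents.

The existence of a transition in the non-compact Abelian Higgs model was
proved by Kennedy and King \cite{KK}, and rigorous results on its phases are
reviewed in \cite{BN}. We know of no earlier proof of continuity at any value
of the couplings. Continuity for the three-dimensional Ising model was
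obtained in \cite{ADS} using random currents. For ferromagnetic plane
rotators, Messager, Miracle-Sol\'e and Pfister \cite{MMP}, following Lebowitz
\cite{Leb}, used duplicate variables to compare Gibbs measures at
temperatures where the free energy is differentiable. Here the
differentiability is what has to be proved.

Several of our tools are borrowed. The half-sum and half-difference of two
replicas are Ginibre's variables \cite{Gin}. Their sign structure underlies
the inequalities of Monroe \cite{Mon} and Dunlop \cite{Dun} for orthogonal
spin components. The induction in Lemma \ref{positive} is of the type used by
Dobrushin \cite{Dob} for polymer models. The passage from a local Ward
identity to an inequality of Simon's type \cite{Sim} is due to Aizenman and
Simon \cite{AS}. Spectral representations along both axes and diagonals were
combined by Aizenman and Duminil-Copin \cite{ADC}. The classical infrared
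bound is that of \cite{FSS}, and Han \cite{Han} has recently obtained one for
interactions of Villain type. Monotonicity comes from a theorem of Regev and
Stephens-Davidowitz \cite{RSD}, whose inequalities were brought to bear on
the Villain model in \cite{AHPS}.

The model and its dual are defined in Section \ref{sec:dual}. In Section
\ref{sec:marginal} we sum out the integer variables of the dual. What remains
is a Villain model with a weak many-body interaction of no particular sign.
The main step is in Section \ref{sec:ineq}. We split two replicas of this
model into moduli and signs, and show that the ferromagnetic interaction of
the signs absorbs the perturbation. It is deduced in Section
\ref{sec:infinite} that all translation-invariant Gibbs measures agree on
invariant observables. Section \ref{sec:infrared} contains the infrared
bound, and the pieces are assembled in Section \ref{sec:phase}. Nothing is
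assumed about the critical point of the Villain model itself.

\section{Notation}
Let $e_1,e_2,e_3$ be the unit vectors of $\ZZ^3$, let $\|x\|=\max_i|x_i|$,
and let $\La_n=\{x:\|x\|\le n\}$. Connectedness refers to the
nearest-neighbour graph. Two sets of vertices \emph{touch} if their graph
distance is at most $1$.

For finite $\La\subset\ZZ^3$, we write $E_\La$ and $P_\La$ for the sets of
edges and plaquettes having all their vertices in $\La$, each with a fixed
orientation. Let $\nabla:\RR^\La\to\RR^{E_\La}$ be the gradient, and let
$d:\RR^{E_\La}\to\RR^{P_\La}$ be the circulation around plaquettes. Their
adjoints are $\nabla^*$ and $d^*$. Recall that $d\nabla=0$ and
$0\le d^*d\le12$.

Let $\TT=\RR/2\pi\ZZ$. Integrals over angles are with respect to normalized
Lebesgue measure, and $\|F\|$ is the supremum norm of a function $F$. A
function of angles $(\theta_x)$ is \emph{$O(2)$-invariant} if it is unchanged
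by $\theta\mapsto-\theta$ and by the addition of a constant to every angle.
For $S\subseteq\ZZ^3$, we set
\[
\partial_S=\sum_{x\in S}\frac{\partial}{\partial\theta_x},\qquad
\|F\|_*=\|F\|+\sup_S\|\partial_SF\|.
\]
The Villain weight with coupling $J>0$ is
\be\label{villain}
V_J(\theta)=\sum_{k\in\ZZ}e^{-k^2/(2J)}e^{ik\theta}
=\sqrt{2\pi J}\sum_{n\in\ZZ}e^{-J(\theta+2\pi n)^2/2}.
\ee
The letters $c$, $C$ denote positive constants that may change from line to
line.

\section{The superconductor and its dual}\label{sec:dual}
The Hamiltonian \eqref{ham} depends only on the gauge-invariant variables
$W=A-\nabla\varphi+2\pi m$ and $v=\operatorname{curl}m$, since
$\operatorname{curl}A=\operatorname{curl}W-2\pi v$. The integer field $v$
has zero divergence, and describes the vortex lines. We place the
superconductor on the lattice dual to $\ZZ^3$, so that $W$ is indexed by the
plaquettes of $\ZZ^3$ and $v$ by its edges. Both are set to zero outside a
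finite connected set $\La$. For $\rho\in\ZZ^\La$, let
\be\label{Zdef}
Z_\La(\rho)=\sum_{\substack{v\in\ZZ^{E_\La}\\ \nabla^*v=\rho}}
\int_{\RR^{P_\La}}\exp\Bigl\{-\frac1{2T}
\bigl(\lambda^{-2}|W|^2+|d^*W-2\pi v|^2\bigr)\Bigr\}\,dW.
\ee
Thus $Z_\La(0)$ is the partition function, and a non-zero $\rho$ inserts
magnetic monopoles, on which vortex lines may end. The \emph{monopole
correlation function} is
\[
G_\La(x,y)=\frac{Z_\La(\delta_x-\delta_y)}{Z_\La(0)}.
\]

The parameters of the dual model are
\be\label{Jkappa}
J=\frac T{4\pi^2},\qquad\kappa=J\lambda^2,
\ee
and we write $Q=Q_\La=J+\kappa d^*d$. Its configurations are the pairs
$(\theta,\om)$ with $\theta\in\TT^\La$ and
$\om\in\nabla\theta+2\pi\ZZ^{E_\La}$. Let $\mu_\La$ be the probability
measure with weight
\be\label{dualweight}
e^{-\om\cdot Q\om/2}=\prod_{e\in E_\La}e^{-J\om_e^2/2}
\prod_{p\in P_\La}e^{-\kappa(d\om)_p^2/2},
\ee
and let $Z^*_\La$ be its normalizing constant. This is a Villain model whose
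vortices carry an additional core energy. The following duality is well
known, see \cite{DH,Pes,TS}.

\begin{prop}\label{duality}
Subject to \eqref{Jkappa},
\[
Z_\La(0)=(2\pi\lambda^2T)^{|P_\La|/2}(2\pi J)^{|E_\La|/2}Z^*_\La,
\qquad
G_\La(x,y)=\mu_\La\bigl(\cos(\theta_x-\theta_y)\bigr).
\]
The last expectation is non-decreasing in $J>0$, in $\kappa\ge0$, and in
$\La$.
\end{prop}

\begin{proof}
Gaussian integration over $W$ gives
\be\label{flows}
Z_\La(\rho)=(2\pi\lambda^2T)^{|P_\La|/2}J^{|E_\La|/2}(\det Q)^{-1/2}
\sum_{v:\,\nabla^*v=\rho}e^{-v\cdot Q^{-1}v/2}.
\ee
By Poisson summation,
\[
\sum_{\om}e^{-\om\cdot Q\om/2}
=(2\pi)^{-|E_\La|/2}(\det Q)^{-1/2}
\sum_{v\in\ZZ^{E_\La}}e^{-v\cdot Q^{-1}v/2}e^{i\theta\cdot\nabla^*v}.
\]
Multiply by $e^{-i\rho\cdot\theta}$ and integrate to obtain both identities.

It is proved in \cite[Section 4]{RSD} that, for a lattice
$L\subset\RR^N$ and $v_0\in\RR^N$, the ratio
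\[
\sum_{v\in L+v_0}e^{-v\cdot Q^{-1}v/2}\Big/
\sum_{v\in L}e^{-v\cdot Q^{-1}v/2}
\]
is non-decreasing in the positive definite matrix $Q$. (A lattice of less
than full rank is treated by adjoining generators and letting their lengths
tend to infinity.) Monotonicity in $J$ and $\kappa$ follows. If
$\La\subseteq\La'$ and $0<\epsilon\le J$, then
$Q_\La\oplus\epsilon\le Q_{\La'}$. As $\epsilon\downarrow0$, the
contribution from those $v$ that use edges outside $E_\La$ vanishes, whence
$G_\La\le G_{\La'}$.
\end{proof}

The limit $G(x)=\lim_{\La\uparrow\ZZ^3}G_\La(y,y+x)$ therefore exists and
does not depend on $y$. It is positive, positive definite, and invariant
under the lattice symmetries fixing the origin. We define the \emph{order
parameter} $M\ge0$, the \emph{susceptibility} $\chi$, and the \emph{vortex
line tension} $\tau$ by
\[
M^2=\lim_{n\to\infty}\frac1{|\La_n|^2}\sum_{x,y\in\La_n}G(x-y),\qquad
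\chi=\sum_xG(x),\qquad
\tau=-\lim_{n\to\infty}\frac{\log G(2ne_1)}{2n}.
\]
The existence of these limits is shown in Section \ref{sec:infrared}. The
monopole correlation length is $1/\tau$. In a superconductor, two monopoles
are tied together by a vortex line, and $M=0$. In the normal phase they may
be separated at finite cost, and $M>0$. By Proposition \ref{duality}, $M$ is
non-decreasing in $T$, and we set
\[
\Tc(\lambda)=\inf\{T:M>0\}.
\]
Here is the main result. Its proof is completed in Section \ref{sec:phase}.

\begin{thm}\label{main}
There exist $0<T_0<T_1<\infty$ such that $\Tc(\lambda)\in[T_0,T_1]$ for
$\lambda\in(0,1]$. Let $0<T_-<T_0$ and $T_1<T_+<\infty$. There exists
$\lambda_0\in(0,1]$ such that the following hold on the set
$T\in(T_-,T_+)$, $\lambda\in(0,\lambda_0)$.
\begin{itemize}
\item[\rm(a)] The pressure
$p(T,\lambda)=\lim_n|\La_n|^{-1}\log Z_{\La_n}(0)$ exists and is
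continuously differentiable. In particular, there is no latent heat.
\item[\rm(b)] The order parameter $M$ is continuous. It vanishes for
$T\le\Tc(\lambda)$, and is strictly positive for $T>\Tc(\lambda)$.
\item[\rm(c)] When $T=\Tc(\lambda)$,
\[
cn\le\sum_{x\in\La_n}G(x)\le Cn^2,\qquad n\ge1.
\]
Furthermore, $\chi\to\infty$ and $\tau\to0$ as $T\uparrow\Tc(\lambda)$.
\end{itemize}
\end{thm}

\section{The angle marginal}\label{sec:marginal}
In Sections \ref{sec:marginal}--\ref{sec:infinite}, $J$ lies in a fixed
compact interval $I\subset(0,\infty)$, on which constants may depend. An
\emph{interaction} is a translation-invariant family $\Phi=(\Phi_X)$,
indexed by the finite connected sets $X$, in which $\Phi_X$ is a continuous
real function of the angles in $X$. Interactions are normed by
$\sum_{X\ni0}\|\Phi_X\|$.

\begin{prop}\label{marginal}
Let $L\ge1$ and $\delta>0$. There exists $\kappa_0>0$ such that, for
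$J\in I$ and $0\le\kappa<\kappa_0$, the law of $\theta$ under $\mu_\La$ has
density proportional to
\be\label{density}
\prod_{\langle x,y\rangle\in E_\La}V_J(\theta_x-\theta_y)\,
\exp\Bigl\{\sum_{X\subseteq\La}\Phi_X(\theta)\Bigr\}.
\ee
The integral of \eqref{density} is $(2\pi J)^{|E_\La|/2}Z^*_\La$. The
interaction $\Phi$ is smooth, $O(2)$-invariant, and independent of $\La$,
and it satisfies
\be\label{small}
\sum_{X\ni0}L^{|X|}\|\Phi_X\|_*\le\delta.
\ee
For $\kappa>0$, the map $(J,\kappa)\mapsto\Phi$ is differentiable in norm.
\end{prop}

\begin{proof}
Fix $\theta$. Under the first product in \eqref{dualweight}, normalized, the
$\om_e$ are independent. We write $\mathbb E$ for the corresponding
expectation, and $b_p=e^{-\kappa(d\om)_p^2/2}-1$. By \eqref{villain}, we have
to compute $\mathbb E\prod_p(1+b_p)$.

Call two plaquettes adjacent if they share an edge, and call a connected set
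$\Gamma$ of plaquettes a polymer. On expanding the product, we obtain the
partition function of a gas of edge-disjoint polymers with activities
\[
z(\Gamma)=\mathbb E\prod_{p\in\Gamma}b_p.
\]
Each activity is an $O(2)$-invariant function of the angles at the vertices
of $\Gamma$.

We allow complex parameters with $\operatorname{dist}(J,I)<\eta$,
$|\operatorname{Im}\theta_x|<\eta$, $\operatorname{Re}\kappa\ge0$, and
$|\kappa|<\kappa_0\le1$. For small $\eta$, the complex `law' of each $\om_e$
has total variation at most $2$ and bounded absolute second moment. Since
$d\nabla=0$, the number $(d\om)_p$ remains real, so that
\[
|b_p|\le\min\bigl\{2,\tfrac12|\kappa|(d\om)_p^2\bigr\}.
\]
A plaquette is adjacent to $12$ others. Hence $\Gamma$ contains at least
$|\Gamma|/13$ edge-disjoint plaquettes. We use the second bound for these and
the first for the rest, and find that
$|z(\Gamma)|\le(C\kappa_0^{1/13})^{|\Gamma|}$.

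The cluster expansion (\cite{KP}, \cite[Chapter 5]{FV}) applies in the
following form. Let $a,\epsilon>0$. If $|z(\Gamma)|\le t^{|\Gamma|}$ with $t$
sufficiently small, the logarithm of the partition function is a sum of
monomials in the activities, indexed by connected clusters of polymers. The
coefficients do not depend on $\La$. When each $z(\Gamma)$ is replaced by
$(te^a)^{|\Gamma|}$, the absolute values of the terms covering a given
plaquette sum to at most $\epsilon$.

Let $\Phi_X$ be the sum of the terms whose cluster has vertex set $X$. Such a
cluster has at least $|X|/4$ plaquettes. Therefore
$\sum_{X\ni0}L^{|X|}\sup|\Phi_X|\to0$ as $\kappa_0\to0$, where the supremum
is over the whole complex domain. Cauchy's estimates in $\theta$ give
\eqref{small}, and those in $(J,\kappa)$ give the differentiability.
\end{proof}

\section{Inequalities for two replicas}\label{sec:ineq}
A \emph{spin} in this section is a pair $s=(\theta,\theta')\in\TT^2$. Let
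$\sG\cong(\ZZ/2\ZZ)^3$ be the group generated by
\be\label{gens}
s\mapsto(\theta',\theta),\qquad
s\mapsto(-\theta,-\theta'),\qquad
s\mapsto(\theta+\pi,\theta'+\pi).
\ee
Let $\alpha$ be a character of $\sG$. A function $F$ of several spins has
\emph{charge} $\alpha$ if, for all $g\in\sG$, it is multiplied by $\alpha(g)$
when $g$ is applied to every spin. It is \emph{neutral} if its charge is
trivial.

Write $\theta=u+v$ and $\theta'=u-v$, which determines $(u,v)\in\TT^2$ up to
the addition of $(\pi,\pi)$. Let
\[
\psi_0(u)=1,\quad\psi_1(u)=\cos u,\quad\psi_2(u)=\sin u,\quad
\psi_3(u)=\sin2u,
\]
and let $\sA=\{0,3\}^2\cup\{1,2\}^2$. For $(i,j)\in\sA$, the product
$R_{ij}(s)=\psi_i(u)\psi_j(v)$ is a well-defined function of $s$. These eight
functions have the eight distinct charges, and so we identify $\sA$ with the
character group of $\sG$. We shall need
\be\label{explicit}
\begin{aligned}
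R_{11}&=\tfrac12(\cos\theta+\cos\theta'),&\qquad
R_{21}&=\tfrac12(\sin\theta+\sin\theta'),\\
R_{30}&=\sin(\theta+\theta'),&
R_{33}&=\tfrac12(\cos2\theta'-\cos2\theta).
\end{aligned}
\ee

Let $U\subset\ZZ^3$ be finite. The weight of an edge $e=\langle x,y\rangle$
is
\[
w_e=V_J(\theta_x-\theta_y)V_J(\theta'_x-\theta'_y).
\]
A \emph{defect} is a bounded, real, neutral function $f$ of the spins in a
specified non-empty connected set $X_f\subseteq U$. For a finite family $\sS$
of defects, let
\[
[F]_\sS=\int F\prod_{e\in E_U}w_e\prod_{f\in\sS}(1+f)\,ds.
\]

Let $K=K(I)\ge1$ be the constant of Lemma \ref{local} below. Fix
$\delta_0\in(0,\frac1{14}]$ such that
\be\label{delta0}
(Ke)^3(e^{21\delta_0}-1)\le\tfrac12.
\ee
Set $a_f=(Ke^2)^{|X_f|}\|f\|$. We call $\sS$ \emph{admissible} if
\[
\sum_{f\in\sS:\,x\in X_f}a_f\le\delta_0,\qquad x\in U.
\]
No condition is placed on the signs of the defects. The next theorem states
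that a local observable is dominated by the function $R_\alpha$ having the
same charge, with a constant independent of the positions of the observables.

\begin{thm}\label{domination}
Let $\sS$ be admissible, and let $k\le3$. For $1\le i\le k$, let
$A_i\subseteq U$ be connected, let $x_i\in A_i$, and let $F_i$ be a bounded
real function of the spins in $A_i$, with charge $\alpha_i$. Let
$R=\prod_iR_{\alpha_i}(s_{x_i})$. Then $[R]_\sS\ge0$, and
\[
\Bigl|\Bigl[\prod_iF_i\Bigr]_\sS\Bigr|
\le2\Bigl(\prod_i(Ke^2)^{|A_i|}\|F_i\|\Bigr)[R]_\sS.
\]
\end{thm}

The proof rests on two lemmas, for which we need one further definition. The
square $(u,v)\in[0,\frac12\pi]^2$ is a fundamental domain for $\sG$. Almost
every spin may thus be written uniquely as $s=gr$, where the \emph{modulus}
$r$ lies in this square and the \emph{sign} $g$ lies in $\sG$. Under Lebesgue
measure, $r$ and $g$ are independent and uniform. Note that
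$R_\alpha(s)=R_\alpha(r)\alpha(g)$, with $R_\alpha(r)\ge0$.

Let $\sC$ be the set of finite sums of functions of the form
$c\prod_x\alpha_x(g_x)$, where $c$ is a bounded non-negative function of the
moduli. The set $\sC$ is closed under sums and products, and its members have
non-negative integrals. For $D\subseteq U$, let
\[
I_D(F)=\int F\prod_{e\in E_U:\,e\cap D\ne\varnothing}w_e
\prod_{x\in D}ds_x.
\]

\begin{lem}\label{local}
We have $w_e\in\sC$. Moreover, there exists $K=K(I)\ge1$ with the following
property. Let $D\subseteq U$ be connected. Let $R$ be a product of at most
three factors $R_\alpha(s_x)$ with $x\in D$, the empty product being allowed.
If $F$ is a bounded real function of the spins in $D$ with the same charge as
$R$, then
\[
K^{|D|}\|F\|\,I_D(R)\pm I_D(F)\in\sC.
\]
\end{lem}

We write $\sS_D$ for the family of those $f\in\sS$ such that $X_f$ does not
touch $D$.

\begin{lem}\label{positive}
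Let $\sS$ be admissible, and let $\Psi\in\sC$ depend on no spin in
$\bigcup_{f\in\sS}X_f$. Then $[\Psi]_\sS\ge0$, and
\begin{align}
\bigl|[\Psi]_\sS-[\Psi]_{\sS\setminus\{f\}}\bigr|
&\le a_f[\Psi]_{\sS\setminus\{f\}},&&f\in\sS,\label{oneout}\\
[\Psi]_{\sS_D}&\le e^{|D|}[\Psi]_\sS,&&D\subseteq U.\label{manyout}
\end{align}
\end{lem}

\begin{proof}[Proof of Lemma \ref{local}]
Multiply together two copies of the Fourier series \eqref{villain}, with
indices $k$ and $l$. The integers $a=k+l$ and $b=k-l$ range over all pairs of
equal parity, and $k^2+l^2=\frac12(a^2+b^2)$. Hence
\[
w_{\langle x,y\rangle}=\sum_{(i,j)\in\sA}h_i(u_x,u_y)h_j(v_x,v_y),
\]
where, with $q_a=e^{-a^2/(4J)}$,
\begin{align*}
h_0(u,u')&=\sum_{a\text{ even}}q_a\cos au\cos au',&
h_3(u,u')&=\sum_{a\text{ even}}q_a\sin au\sin au',\\
h_1(u,u')&=\sum_{a\text{ odd}}q_a\cos au\cos au',&
h_2(u,u')&=\sum_{a\text{ odd}}q_a\sin au\sin au'.
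\end{align*}
In each variable, $h_i$ transforms as $\psi_i$ under $u\mapsto-u$ and
$u\mapsto u+\pi$.

On $[0,\frac12\pi]$, the $h_i$ are positive multiples of the heat kernels
for the four choices of Neumann or Dirichlet condition at the two endpoints,
and the $\psi_i$ are the ground states. The quotient
$h_i(u,u')/(\psi_i(u)\psi_i(u'))$ extends to a function that is jointly
continuous in $J$ and in $(u,u')\in[0,\frac12\pi]^2$. It is strictly
positive. This follows from the maximum principle and Hopf's lemma, and at
the corners from the semigroup property. Consequently,
\be\label{edge}
w_{\langle x,y\rangle}=\sum_{\alpha\in\sA}w_\alpha(r_x,r_y)
\alpha(g_x)\alpha(g_y),
\ee
where, uniformly in $J\in I$,
\be\label{harnack}
cR_\alpha(r)R_\alpha(r')\le w_\alpha(r,r')\le CR_\alpha(r)R_\alpha(r').
\ee
In particular, $w_e\in\sC$.

Let $B$ be the set of edges $e\in E_U$ joining some $x(e)\in D$ to some
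$y(e)\notin D$. We expand these edges by \eqref{edge}, obtaining
\[
I_D(F)=\sum_{(\alpha_e)\in\sA^B}c_F\prod_{e\in B}\alpha_e(g_{y(e)}),
\]
where
\[
c_F=\int F\prod_{e\in E_D}w_e
\prod_{e\in B}w_{\alpha_e}(r_{x(e)},r_{y(e)})\,\alpha_e(g_{x(e)})
\prod_{x\in D}ds_x.
\]
It suffices to show that $|c_F|\le K^{|D|}\|F\|c_R$ for each $(\alpha_e)$.
By applying an element of $\sG$ to all spins in $D$, we see that
$c_F=c_R=0$ unless $\prod_{e\in B}\alpha_e$ is the common charge of $F$ and
$R$. Suppose that it is, and let $\Pi=\prod_{e\in B}R_{\alpha_e}(r_{y(e)})$.
By \eqref{harnack}, $|c_F|\le C^{|D|}\|F\|\Pi$.

To bound $c_R$ from below, expand the edges of $E_D$ also, and sum over the
signs. Every term is non-negative. A term survives if, at each vertex of $D$,
the characters of the incident edges and of the factors of $R$ have trivial
product. There is such a term: give the trivial character to the edges of
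$E_D$ outside a spanning tree, and determine the others by removing leaves
one at a time. The condition at the last vertex holds by our assumption on
$\prod_{e\in B}\alpha_e$. In this term, restrict every modulus in $D$ to
$[\frac18\pi,\frac38\pi]^2$. By \eqref{harnack}, $c_R\ge c^{|D|}\Pi$, and the
claim follows.
\end{proof}

The other two proofs use an expansion around a set $A\subseteq U$. Split a
subfamily $\sT\subseteq\sS$ into components, two defects being adjacent when
their sets touch. We say that $\sT$ is \emph{attached to $A$} if each
component contains a defect whose set touches $A$; the empty family is
attached. Let $D(\sT)=A\cup\bigcup_{f\in\sT}X_f$. Expand $\prod(1+f)$, retain
the components that touch $A$, and resum the others. This gives
\be\label{expand}
[F]_\sS=\sum_{\sT\text{ attached to }A}
\Bigl[F\prod_{f\in\sT}f\Bigr]_{\sS_{D(\sT)}}.
\ee

Let $t_f=(Ke)^{|X_f|}\|f\|$, so that $a_f=t_fe^{|X_f|}$. For admissible
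$\sS$,
\be\label{tree}
\sum_{\sT\text{ attached to }A}\ \prod_{f\in\sT}t_f\le e^{7\delta_0|A|}.
\ee
This holds by induction on $|\sS|$. Each component of $\sT$ consists of a
defect $f$ touching $A$, together with a subfamily of $\sS\setminus\{f\}$
attached to $X_f$. The left side of \eqref{tree} is therefore at most
$\prod(1+t_fe^{|X_f|})$, the product being over the defects touching $A$.
Their $a_f$ sum to at most $7\delta_0|A|$, since at most $7|A|$ vertices lie
within distance $1$ of $A$.

\begin{proof}[Proof of Lemma \ref{positive}]
We use induction on $|\sS|$, for all $U$ and $\Psi$ simultaneously. The case
$\sS=\varnothing$ holds since $w_e\in\sC$.

Let $f\in\sS$ and $\sS'=\sS\setminus\{f\}$. The difference in
\eqref{oneout} equals $[\Psi f]_{\sS'}$, which we expand by \eqref{expand}
with $A=X_f$. Consider the term of $\sT$, and write $D=D(\sT)$ and
$F=f\prod_{h\in\sT}h$. The set $D$ is connected, $F$ is neutral, and $\Psi$
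depends on no spin in $D$. By Lemma \ref{local}, the two functions
\[
\Psi\cdot\bigl(K^{|D|}\|F\|I_D(1)\pm I_D(F)\bigr)
\]
belong to $\sC$. The second factor involves only neighbours of $D$. Thus
neither function depends on the spins of a defect in $\sS'_D$. The induction
hypothesis, applied to the family $\sS'_D$ in $U\setminus D$, yields
\[
\bigl|[\Psi F]_{\sS'_D}\bigr|\le K^{|D|}\|F\|\,[\Psi]_{\sS'_D}.
\]
By \eqref{manyout} for $\sS'$, the right side is at most
$t_f\bigl(\prod_{h\in\sT}t_h\bigr)[\Psi]_{\sS'}$. We sum over $\sT$ by
\eqref{tree} to obtain \eqref{oneout}.

Since $a_f\le\frac12$, it follows that
$[\Psi]_\sS\ge e^{-2a_f}[\Psi]_{\sS'}\ge0$. On removing one by one the
defects touching a given set $D$, we obtain \eqref{manyout}, because
$14\delta_0\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{domination}]
Let $A_0=\{x_1,\dots,x_k\}$ and $Y=[R]_{\sS_{A_0}}$. By Lemma
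\ref{positive}, $Y\ge0$. Apply \eqref{expand} to $\prod_iF_i$ with
$A=\bigcup_iA_i$, and consider the term of $\sT$.

Each $A_i$, and each $X_f$ with $f\in\sT$, lies in a single component of
$D=D(\sT)$. The integral over $D$ factorizes over these components, and Lemma
\ref{local} applies to each, with the corresponding factors of $R$. If
$B_l\pm B'_l\in\sC$ for every $l$, then
$\prod_lB_l\pm\prod_lB'_l\in\sC$. Hence, by Lemma \ref{positive} in
$U\setminus D$, the term has absolute value at most
\[
K^{|D|}\prod_i\|F_i\|\prod_{f\in\sT}\|f\|\cdot[R]_{\sS_D}.
\]
By \eqref{manyout} for the family $\sS_{A_0}$, we have
$[R]_{\sS_D}\le e^{|D|}Y$. The term is therefore bounded by
\be\label{term}
\prod_i\bigl((Ke)^{|A_i|}\|F_i\|\bigr)\prod_{f\in\sT}t_f\cdot Y.
\ee
By \eqref{tree},
\[
\Bigl|\Bigl[\prod_iF_i\Bigr]_\sS\Bigr|
\le\prod_i\bigl((Ke^2)^{|A_i|}\|F_i\|\bigr)\cdot Y.
\]

It remains to show that $[R]_\sS\ge\frac12Y$. Take $A_i=\{x_i\}$ and
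$F_i=R_{\alpha_i}(s_{x_i})$ in the same expansion. The term
$\sT=\varnothing$ equals $Y$. By \eqref{term}, \eqref{tree} and
\eqref{delta0}, the remaining terms sum in absolute value to at most
$\frac12Y$.
\end{proof}

\section{Infinite-volume measures}\label{sec:infinite}
We now fix $\kappa_0$ by taking $L=Ke^2$ and $\delta=\frac18\delta_0$ in
Proposition \ref{marginal}. Throughout this section, $J$ lies in the interior
of $I$, and $0<\kappa<\kappa_0$. Let $\widehat\Phi$ be the interaction
obtained by adding to $\Phi$ the edge terms $\log V_J(\theta_x-\theta_y)$.
The term `Gibbs measure' refers to $\widehat\Phi$.

\begin{thm}\label{unique}
Any two translation-invariant Gibbs measures give the same expectation to
every continuous $O(2)$-invariant function.
\end{thm}

\begin{thm}\label{smooth}
The limit $p^*(J,\kappa)=\lim_n|\La_n|^{-1}\log Z^*_{\La_n}$ exists and is
continuously differentiable. For each $x$, $G(x)$ is a continuous function of
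$(J,\kappa)$.
\end{thm}

\begin{thm}\label{simon}
There exists $C_1=C_1(I)$ such that
\[
G(x)\le C_1\sum_{y:\,\|y\|=n}G(y)G(x-y),\qquad\|x\|>n\ge1.
\]
\end{thm}

The proofs use the following standard facts about interactions of finite norm
on a compact spin space, see \cite[Chapters 4, 14--16]{Geo}.
\begin{itemize}
\item[(i)] The pressure exists, and is a convex Lipschitz function of the
interaction.
\item[(ii)] The pressure of $\widehat\Phi$ is the maximum of
$\mathrm{ent}(\mu)+\mu\bigl(\sum_{X\ni0}\widehat\Phi_X/|X|\bigr)$ over
translation-invariant $\mu$, where $\mathrm{ent}$ denotes specific entropy.
The maximizers are the translation-invariant Gibbs measures, and each is a
mixture of ergodic Gibbs measures.
\item[(iii)] The right derivative of the pressure in the direction $\Psi$ is
the largest value of $\mu\bigl(\sum_{X\ni0}\Psi_X/|X|\bigr)$ among these
maximizers.
\item[(iv)] When interactions converge in norm, weak limits of their Gibbs
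measures are Gibbs measures for the limit.
\end{itemize}

Two independent copies of \eqref{density} correspond, in the notation of
Section \ref{sec:ineq} with $U=\La$, to the family $\sS^\Phi$ of defects
\[
f_X=e^{\Phi_X(\theta)+\Phi_X(\theta')}-1,\qquad X\subseteq\La.
\]
These are neutral, and $\|f_X\|\le4\|\Phi_X\|$. By \eqref{small},
$\sS^\Phi$ is admissible even with $\frac12\delta_0$ in place of $\delta_0$.
The other half of the allowance is spent in the next proof.

\begin{proof}[Proof of Theorem \ref{unique}]
By approximation and ergodic decomposition, it suffices to consider two
ergodic Gibbs measures $\mu$, $\mu'$, and a real $O(2)$-invariant continuous
function $F$ of the angles in a finite connected set $A\ni0$. Let $F_x$ be
its translate by $x$, and let
\[
\Delta_x=F_x(\theta)-F_x(\theta'),\qquad\Sigma_x=R_{33}(s_x).
\]
Both functions change sign under the first map of \eqref{gens}, and are
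invariant under the other two. They therefore have the same charge.

Fix $z\in\ZZ^3$. By Theorem \ref{domination}, there is a constant $C_F$,
\emph{independent of $z$}, such that the neutral function
\[
N_x=C_F\Sigma_x\Sigma_{x+z}-\Delta_x\Delta_{x+z}
\]
satisfies $[N_x]_\sS\ge0$ for every admissible $\sS$, provided that $A+x$ and
$A+x+z$ lie in $\La$.

Choose a finite connected set $B\supseteq A\cup(A+z)$. For each $x$ with
$B+x\subseteq\La$, regard $-\epsilon N_x$ as a defect on $B+x$. If
$\epsilon>0$ is small enough, depending on $F$ and $z$ but not on $\La$, all
these defects may be added to $\sS^\Phi$ without loss of admissibility. Add
them one at a time. Each step replaces the current value $[1]_\sS$ by
$[1]_\sS-\epsilon[N_x]_\sS$, which is no larger. Hence
\be\label{decrease}
\Bigl[\prod_{x:\,B+x\subseteq\La}(1-\epsilon N_x)\Bigr]_{\sS^\Phi}
\le[1]_{\sS^\Phi}.
\ee

Thus the addition of the terms $\log(1-\epsilon N_x)$ does not increase the
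pressure of the two-replica system. The measure $\nu=\mu\times\mu'$ is a
maximizer in (ii) for this system without the additional terms. Using $\nu$
as a trial measure for the system with them, we deduce that
$\nu(\log(1-\epsilon N_0))\le0$. Let $\epsilon\downarrow0$ to find that
\[
\nu(\Delta_0\Delta_z)\le C_F\,\nu(\Sigma_0\Sigma_z),\qquad z\in\ZZ^3.
\]

Average over $z\in\La_n$, and let $n\to\infty$. By \eqref{explicit} and the
ergodic theorem, applied to $\mu$ and $\mu'$ separately,
\be\label{compare}
\bigl(\mu(F)-\mu'(F)\bigr)^2\le\tfrac14C_F
\bigl(\mu(\cos2\theta_0)-\mu'(\cos2\theta_0)\bigr)^2.
\ee
A global rotation takes $\mu$ to another ergodic Gibbs measure. It leaves
$\mu(F)$ unchanged, and multiplies $\mu(e^{2i\theta_0})$ by an arbitrary
phase. We may therefore rotate $\mu$ and $\mu'$ so that both expectations on
the right side of \eqref{compare} vanish. Hence $\mu(F)=\mu'(F)$.
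\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
By Proposition \ref{marginal} and (i), $p^*$ exists and equals the pressure
of $\widehat\Phi$ minus $\frac32\log(2\pi J)$. The partial derivatives of
$\widehat\Phi$ in $J$ and $\kappa$ are $O(2)$-invariant interactions. By
(iii) and Theorem \ref{unique}, the pressure has a two-sided derivative in
every such direction. Since the pressure is Lipschitz, $p^*$ has both partial
derivatives. It is convex by \eqref{dualweight}, and is therefore
continuously differentiable.

Average the law of $\theta$ under $\mu_{\La_n}$ over the translations by
vectors of $\La_n$. Any weak limit point $\mu$ is a translation-invariant
Gibbs measure. By monotonicity in the volume,
$\mu(\cos(\theta_0-\theta_x))=G(x)$. By Theorem \ref{unique}, the same holds
for every translation-invariant Gibbs measure. The continuity of $G(x)$
follows by (iv) and compactness.
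\end{proof}

\begin{proof}[Proof of Theorem \ref{simon}]
Let $S=\La_n$, let $\La$ be a box containing $S$ and $x$, and let
$j_X=\partial_S\widehat\Phi_X$. Since
$\partial_S(\cos\theta_x\sin\theta_0)=\cos\theta_x\cos\theta_0$, integration
by parts gives the Ward identity
\be\label{ward}
\tfrac12G_\La(0,x)
=-\sum_{X\subseteq\La}\mu_\La(j_X\cos\theta_x\sin\theta_0).
\ee
By rotation invariance, $j_X=0$ unless $X$ meets both $S$ and its complement.
In that case $X$, being connected, contains a vertex $y$ with $\|y\|=n$.

The function $j_X$ is invariant under rotations and odd under
$\theta\mapsto-\theta$. Therefore $j_X(\theta)+j_X(\theta')$ has the charge
of $R_{30}$. Write $\langle\cdot\rangle$ for expectation under
$\mu_\La\times\mu_\La$. By \eqref{explicit} and the $O(2)$-symmetry of each
replica,
\begin{align*}
\bigl\langle R_{11}(s_x)R_{21}(s_0)
\bigl(j_X(\theta)+j_X(\theta')\bigr)\bigr\rangle
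&=\tfrac12\mu_\La(j_X\cos\theta_x\sin\theta_0),\\
\bigl\langle R_{11}(s_x)R_{21}(s_0)R_{30}(s_y)\bigr\rangle
&=\tfrac18G_\La(x,y)G_\La(0,y).
\end{align*}
By Theorem \ref{domination} with $k=3$, and Proposition \ref{duality},
\[
\bigl|\mu_\La(j_X\cos\theta_x\sin\theta_0)\bigr|
\le C(Ke^2)^{|X|}\|\widehat\Phi_X\|_*\,G(y)G(x-y).
\]
The sum of $(Ke^2)^{|X|}\|\widehat\Phi_X\|_*$ over $X\ni y$ is bounded, by
\eqref{small} and the smoothness of $\log V_J$. Substitute into
\eqref{ward}, and let $\La\uparrow\ZZ^3$.
\end{proof}

\section{An infrared bound}\label{sec:infrared}
In order to pass from the continuity of each $G(x)$ to that of $M$, we need
the limit defining $M$ to be uniform in the parameters. The results of this
section hold for all $J>0$ and $\kappa\ge0$, with absolute constants.

Since $G$ is positive definite with $G(0)=1$, there is a probability measure
$\sigma$ on $\TT^3=(-\pi,\pi]^3$ such that
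$G(x)=\int e^{ik\cdot x}\sigma(dk)$. It follows that the limit $M^2$ exists
and equals $\sigma(\{0\})$.

\begin{thm}\label{infrared}
For $0<r\le\pi$,
\be\label{irb}
\sigma(0<\|k\|\le r)\le Cr\bigl(1-G(e_1)\bigr).
\ee
Consequently,
\be\label{uniform}
0\le\frac1{|\La_n|^2}\sum_{x,y\in\La_n}G(x-y)-M^2\le\frac Cn,
\qquad n\ge1.
\ee
\end{thm}

Let $\xi$ be one of the vectors $2e_1$, $e_1-e_2$, $e_1-e_3$, and let
$\gamma_\xi$ be, respectively, $\pi e_1$, $\pi(e_1+e_2)$, $\pi(e_1+e_3)$.
Let $\vartheta$ be the reflection in the plane $\xi^\perp$.

\begin{lem}\label{rp}
If $f$ is finitely supported in $\{x:x\cdot\xi\ge0\}$, then
\be\label{rpineq}
\sum_{x,y}\overline{f(x)}f(y)G(\vartheta x-y)\ge0.
\ee
If $1-\cos(k\cdot\xi)\ge\eta>0$ throughout a Borel set $B\subseteq\TT^3$,
then
\be\label{shift}
\sigma(B)\le\frac2\eta
\bigl(\sigma(B+t\xi)+\sigma(B+t\xi+\gamma_\xi)\bigr),\qquad t\in\RR.
\ee
\end{lem}

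\begin{proof}
The box $\La_n$ is symmetric under $\vartheta$, and each of its edges lies in
one of the two closed half-spaces. Condition $\mu_{\La_n}$ on the variables
of the vertices and edges in $\xi^\perp$. The two halves then have
mirror-image weights. They interact only through the plaquettes cut
diagonally by the plane, of which there are none when $\xi=2e_1$.

For such a plaquette, $(d\om)_p=\pm(b-\vartheta b)$, where $b$ is the sum of
$\om$ along its two edges on one side. The factor
$e^{-\kappa(b-\vartheta b)^2/2}$ is a Gaussian average over $t$ of
$e^{itb}e^{-it\vartheta b}$. Hence
$\mu_{\La_n}(F\,\overline{\vartheta F})\ge0$ for any function $F$ of the
variables in one closed half-space. Take $F=\sum_yf(y)e^{-i\theta_y}$, and
let $n\to\infty$ to obtain \eqref{rpineq}.

Now let $f$ be finitely supported in $\xi^\perp$, and set
\[
m_l=\sum_{x,y}\overline{f(x)}f(y)G(x-y-l\xi),\qquad l\in\ZZ.
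\]
This sequence is bounded and even. Apply \eqref{rpineq} to linear
combinations of the translates of $f$ by $l\xi$, $l\ge0$, and then to those
of its translates by $l\xi+e_1$. Since $\vartheta e_1=e_1-\xi$, we find that
the matrices $(m_{l+l'})$ and $(m_{l+l'+1})$ are positive semi-definite. By
the solution of the Stieltjes moment problem, and boundedness,
\be\label{moments}
m_l=\int_{[0,1]}\zeta^{|l|}\,\rho_f(d\zeta)
\ee
for some finite positive measure $\rho_f$.

The $m_l$ are the Fourier coefficients of the image of $|\widehat f|^2\sigma$
under $k\mapsto k\cdot\xi$, where $\widehat f(k)=\sum_yf(y)e^{-ik\cdot y}$.
By \eqref{moments}, this image is a mixture of an atom at $0$ and of the
Poisson kernels
\[
\mathsf p_\zeta(q)=\frac{1-\zeta^2}{(1-\zeta)^2+2\zeta(1-\cos q)},
\qquad0\le\zeta<1.
\]
If $1-\cos q\ge\eta$, then
$\mathsf p_\zeta(q)\le(2/\eta)\mathsf p_\zeta(q')$ for every $q'$.

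Let $\xi',\xi''$ be a basis of $\xi^\perp\cap\ZZ^3$, and let
$\widetilde\sigma$ be the image of $\sigma$ under
$h(k)=(k\cdot\xi,k\cdot\xi',k\cdot\xi'')$. The functions $|\widehat f|^2$ are
dense among the non-negative continuous functions of the last two
coordinates. Therefore,
\[
\widetilde\sigma(B')\le\frac2\eta\,\widetilde\sigma\bigl(B'+(t',0,0)\bigr)
\]
for all $t'$, and all Borel sets $B'$ whose first coordinate $q$ satisfies
$1-\cos q\ge\eta$. The homomorphism $h$ of $\TT^3$ has kernel
$\{0,\gamma_\xi\}$, and \eqref{shift} follows on taking $B'=h(B)$ and
$t'=t|\xi|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infrared}]
Note that $\int(1-\cos k_i)\,d\sigma=1-G(e_1)$ for each $i$. In particular,
$\sigma(\|k\|>\frac1{20})\le C(1-G(e_1))$. By symmetry and dyadic summation,
it suffices for \eqref{irb} to prove the same bound for the set
\[
B=\bigl\{k:\tfrac12r<|k_1|\le r,\ |k_2|\le r,\ |k_3|\le r\bigr\},
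\qquad r\le\tfrac1{20}.
\]

Let $t_1\in[1,1.1]$ and $t_2,t_3\in[0,0.1]$. We use \eqref{shift} three
times, with the successive shifts $t_1e_1$, $t_2(e_1-e_2)$, $t_3(e_1-e_3)$.
At the first step we may take $\eta=cr^2$. At the second and third steps, the
relevant quantities $k_1-k_2$ and $k_1-k_3$ lie in $[0.9,1.4]+\pi\ZZ$, and we
may take $\eta=\frac13$. On the final sets, $k_1$ lies in $[0.9,1.4]+\pi\ZZ$
also.

Let $\sigma_1$ be the restriction of $\sigma$ to
$\{1-\cos k_1\ge\frac13\}$. Its total mass is at most $3(1-G(e_1))$, and we
have shown that
\[
\sigma(B)\le\frac C{r^2}\sum_{\gamma\in\{0,\pi\}^3}
\sigma_1\bigl(B+t_1e_1+t_2(e_1-e_2)+t_3(e_1-e_3)+\gamma\bigr).
\]
Average over $(t_1,t_2,t_3)$. The three directions are linearly independent,
and $B$ has volume at most $8r^3$. By Fubini's theorem, each summand has
average at most $Cr^3\sigma_1(\TT^3)$. This proves \eqref{irb}.

The middle expression in \eqref{uniform} is the integral over $k\ne0$ of
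\[
|\La_n|^{-2}\Bigl|\sum_{x\in\La_n}e^{ik\cdot x}\Bigr|^2
\le\min\Bigl\{1,\frac C{(n\|k\|)^2}\Bigr\}.
\]
We sum \eqref{irb} over dyadic shells to obtain \eqref{uniform}.
\end{proof}

We record two consequences for the line tension. By \eqref{moments} with
$\xi=2e_1$ and $f=\delta_0$, the $G(2ne_1)$ are the moments of a probability
measure on $[0,1]$. Hence $G(2ne_1)^{1/n}$ is non-decreasing, so that $\tau$
exists and
\be\label{tauinf}
\tau=\inf_{n\ge1}\Bigl\{-\frac{\log G(2ne_1)}{2n}\Bigr\}.
\ee
By the Cauchy--Schwarz inequality for the form \eqref{rpineq}, we have
$G(x)^2\le G(2le_1)G(2l'e_1)$ whenever $x_1=l+l'$ with $l,l'\ge0$. By
\eqref{tauinf} and symmetry,
\be\label{taubound}
G(x)\le e^{-\tau\|x\|},\qquad x\in\ZZ^3.
\ee

\section{The phase diagram}\label{sec:phase}
We may now return to the superconductor.

\begin{proof}[Proof of Theorem \ref{main}]
We first locate the transition. Comparison with the single edge
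$\La=\{0,e_1\}$ gives $G(e_1)\ge e^{-1/(2J)}$. By \eqref{irb} with $r=\pi$,
\[
1-M^2\le C\bigl(1-e^{-1/(2J)}\bigr).
\]
Thus $M>0$ when $T$ exceeds an absolute constant $T_1$.

For $\lambda\le1$ we have $Q\le13J$. By the monotonicity in $Q$ used for
Proposition \ref{duality}, $G$ is at most the two-point function of the
Villain model with coupling $13J$. Now $V_{13J}\to1$ uniformly as $J\to0$.
For small $J$, this two-point function therefore decays exponentially, by
Dobrushin's uniqueness theorem \cite[Chapter 8]{Geo}. Thus $M=0$ when $T$ is
less than an absolute constant $T_0>0$.

Given $T_\pm$, let $I=[T_-/4\pi^2,T_+/4\pi^2]$, and let $\kappa_0$ be as in
Section \ref{sec:infinite}. Choose $\lambda_0\in(0,1]$ with
$\lambda_0^2T_+\le4\pi^2\kappa_0$. The results of Section
\ref{sec:infinite} then hold for all the pairs $(T,\lambda)$ in question.

\smallskip\noindent
(a) By Proposition \ref{duality},
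\[
p(T,\lambda)=3\log(\lambda T)
+p^*\Bigl(\frac T{4\pi^2},\frac{\lambda^2T}{4\pi^2}\Bigr),
\]
and the claim follows by Theorem \ref{smooth}.

\smallskip\noindent
(b) By Theorem \ref{smooth} and \eqref{uniform}, $M^2$ is a uniform limit of
continuous functions. It vanishes for $T<\Tc$, and hence at $\Tc$. It is
positive for $T>\Tc$ by monotonicity.

\smallskip\noindent
(c) Let $\phi_n=C_1\sum_{\|y\|=n}G(y)$ and
$\ell=\limsup_{\|x\|\to\infty}G(x)$. By Theorem \ref{simon},
$\ell\le\phi_n\ell$. When $T>\Tc$ we have $\ell\ge M^2>0$, and so
$\phi_n\ge1$. By continuity,
\be\label{critical}
\sum_{y:\,\|y\|=n}G(y)\ge\frac1{C_1},\qquad n\ge1,\quad T=\Tc.
\ee
This gives the lower bound. For the upper bound, note that
\[
|\La_n|\sum_{x\in\La_n}G(x)\le\sum_{x,y\in\La_{2n}}G(x-y),
\]
and use \eqref{uniform} with $M=0$.

By \eqref{critical} and \eqref{taubound}, $\chi=\infty$ and $\tau=0$ at
$\Tc$. As a sum of non-negative continuous functions, $\chi$ is lower
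semicontinuous. By \eqref{tauinf}, $\tau$ is upper semicontinuous. Therefore
$\chi\to\infty$ and $\tau\to0$ as $T\uparrow\Tc$.
\end{proof}

Three parts of the picture of Dasgupta and Halperin remain unproved here.
First, the transition is expected to be continuous for every $\lambda$. The
smallness of $\lambda$ entered the proof of continuity only through
Proposition \ref{marginal}, but it is essential there. Secondly, one expects
that $\tau>0$ for all $T<\Tc$. We have not excluded an interval below $\Tc$
on which $\tau$ and $M$ both vanish. Finally, the critical exponents should
be those of the XY model, whereas Theorem \ref{main}(c) supplies only
power-law bounds.

\end{document}
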